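\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Gd}{\Gamma^{\circ}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\br}[1]{\langle #1\rangle}
\begin{document}

\title[Linear repetitivity and small divisors]{Linear repetitivity and small divisors\\ for cut and project sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Linearly repetitive point sets are the standard models of perfectly ordered quasicrystals, and Lagarias and Pleasants asked which cut and project sets have this property. For polytopal windows the answer is known. As in the theorem of Morse and Hedlund on Sturmian sequences, it imposes a condition of bad approximability on the physical space.

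In this paper we determine what linear repetitivity requires of the physical space when the shape of the window is not prescribed, in every dimension and codimension. A linearly repetitive cut and project set whose window has boundary of less than full box dimension exists if and only if the physical space and its orthogonal complement are both Diophantine, with any exponent. One with an arbitrary bounded window exists if and only if the physical space satisfies the Brjuno condition, and it can then be taken to be a regular model set over a compact extension of the internal space. In particular, a minimal translation of a torus is a factor of a linearly recurrent subshift if and only if it satisfies the Brjuno condition.
\end{abstract}

\maketitle

\section{Introduction}

Call a Delone set $Y\subseteq\R^d$ {\bf linearly repetitive (LR)} if, for some $C>0$ and all $r\ge1$, a copy of each of its patches of radius $r$ can be found within distance $Cr$ of any point of $\R^d$. The systematic study of this property goes back to Durand \cite{Dur} for subshifts and to Lagarias and Pleasants \cite{LP} for point sets. Patches in an aperiodic set cannot recur at a faster rate. LR sets have uniform patch frequencies and satisfy uniform subadditive ergodic theorems \cite{BBL,DL}, which are basic tools in the study of Schr\"odinger operators and lattice gases on quasicrystals.

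Lagarias and Pleasants \cite[Problem 8.3]{LP} posed the problem of deciding which cut and project sets are LR. The model for an answer is the theorem of Morse and Hedlund \cite{MH}, by which a Sturmian sequence is LR exactly when its slope is badly approximable. Haynes, Koivusalo and Walton \cite{HKW} extended this to cubical windows in all dimensions. Koivusalo and Walton \cite{KW} treated a large class of convex polytopes, and Walton \cite{Wal} completed the polytopal case. In all of these results LR forces a condition of bad approximability on the physical space. Beyond polytopes there are important examples with fractal windows, which come from substitutions and from continued fraction algorithms \cite{Rau,BST,HaKW}.

This leaves a basic question. How much of the arithmetic in these theorems is due to linear repetitivity, and how much to the flat faces of the window? We answer it by classifying the physical spaces which carry LR cut and project sets. Bad approximability plays no role in the answer. Its place is taken by the two classical conditions of the theory of small divisors.

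Throughout, $E$ is a $d$-dimensional subspace of $\R^k$, $0<d<k$, such that neither $E$ nor $E^\perp$ contains a nonzero integer vector. These are the usual assumptions of aperiodicity and total irrationality. The remaining terms are defined at the end of this section.

\begin{theorem}\label{thm.D}
There is an LR cut and project set with physical space $E$, whose window has boundary of upper box dimension less than $k-d$, if and only if
\begin{itemize}
\item[(D)] there are $c,\tau>0$ such that, for all nonzero $m\in\Z^k$,
\[\dist(m,E)\ge c|m|^{-\tau}\quad\text{and}\quad\dist(m,E^\perp)\ge c|m|^{-\tau}.\]
\end{itemize}
When {\rm(D)} holds the window can be taken to be regular, to give an LR set for every regular shift, and to lie between any given compact set and any open set containing it.
\end{theorem}

The hypothesis on the window says that the $\delta$-neighborhood of its boundary has volume $O(\delta^\epsilon)$ for some $\epsilon>0$. It is satisfied by polytopes, convex bodies and Lipschitz domains, and by many fractals. For $k=2$, condition (D) says that the slope of $E$ is not a Liouville number. It holds for every $E$ as above which is defined over the algebraic numbers. There is no restriction on $d$ and $k$, whereas cubical and canonical windows are never LR when $d<k/2$ \cite{HKW}.

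If nothing is asked of the window there is still an obstruction, and we can identify it exactly. Put $\omega(H)=\min\{\dist(m,E^\perp):m\in\Z^k,\ 0<|m|\le H\}$.

\begin{theorem}\label{thm.B}
There is an LR cut and project set with physical space $E$ and some bounded window if and only if
\begin{itemize}
\item[(B)] $\displaystyle\sum_{i\ge0}2^{-i}\log\big(1/\omega(2^i)\big)<\infty$.
\end{itemize}
When {\rm(B)} holds the set can be taken to be a regular model set over a compact extension of the internal space.
\end{theorem}

Regular model sets have pure point diffraction \cite{Sch}, so the sets in Theorem \ref{thm.B} are quasicrystals in the physical sense. Condition (B) is the one introduced by Brjuno \cite{Brj} for problems of analytic linearization. For $k=2$ it says that the slope is a Brjuno number, that is, the denominators of its convergents satisfy $\sum q_i^{-1}\log q_{i+1}<\infty$.

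The case $d=1$ has a purely dynamical formulation. A subshift is {\bf linearly recurrent} if, for some $C$ and all $r$, each of its words of length $r$ occurs in each of its words of length $Cr$. Bressaud, Durand and Maass \cite{BDM} characterized the continuous eigenvalues of a given linearly recurrent system. We determine which numbers occur at all.

\begin{corollary}\label{cor.Rot}
A minimal translation $x\mapsto x+\alpha$ of $\R^n/\Z^n$ is a topological factor of a linearly recurrent subshift if and only if the line $\R(1,\alpha)$ satisfies {\rm(B)}. In particular, for irrational $\alpha\in\R$, the number $e^{2\pi i\alpha}$ is a continuous eigenvalue of some linearly recurrent subshift if and only if $\alpha$ is a Brjuno number.
\end{corollary}

Our theorems classify physical spaces, and do not list all LR windows for a given one. We also do not determine the exact condition for regular Euclidean windows whose boundaries may have full dimension. It lies between (D) and (B), and we show in Section \ref{sec.Ex} that it is strictly stronger than (B). Thus the compact extension in Theorem \ref{thm.B} cannot be omitted.

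Let us describe the proofs. Bad approximability means that a lattice stays in a compact set when the physical and internal spaces are rescaled against each other. In Section \ref{sec.Tow} we restore this compactness by adding one or two auxiliary frequencies and passing, at each scale, to a random extension of prime index. Under (D) the auxiliary frequencies are repeatedly moved into the original frequency module, so that none of them survives in the limit. In Section \ref{sec.Geo} we turn the resulting sequence of lattices into a hierarchical point set, in which every possible local pattern is planted at every scale. The necessity of (D) is proved by Fourier analysis, and that of (B) by a telescoping argument.

Several ideas are borrowed. The random extensions are controlled by a height function in the spirit of Eskin and Margulis \cite{EM}. Completing a Diophantine number to a weighted badly approximable pair is a theme of \cite{BPV}, and the successive perturbation of frequencies recalls the method of Anosov and Katok \cite{AK}. Our hierarchies are relatives of the tower systems of \cite{AC} and the nonstationary Markov partitions of \cite{ABMST}, and we recover a window from a point set much as in \cite{BLM}. The summability of return vectors in Section \ref{sec.B} is a version of the criteria of \cite{BDM,CGM}.

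We now give the definitions. Fix a complement $F$ to $E$ with $F\cap\Z^k=\{0\}$, and let $\pi$ be the projection onto $E$ along $F$. We call $E$ the {\bf physical space} and $F$ the {\bf internal space}. A {\bf window} is a bounded set $\W\subseteq F$, and the {\bf cut and project set} with shift $s\in\R^k$ is
\[Y_s=\pi\big((\Z^k+s)\cap(E+\W)\big).\]
The window is {\bf regular} if it is the closure of its nonempty interior and its boundary is null. The shift is {\bf regular} if $\Z^k+s$ misses $E+\partial\W$.

A {\bf compact extension} of $F$ is a locally compact abelian group $G$, together with a proper continuous homomorphism of $G$ onto $F$, and a homomorphism $m\mapsto m^*$ from $\Z^k$ to $G$ which has dense image and lifts the projection to $F$. The points $(\pi(m),m^*)$ then form a lattice in $E\times G$. A {\bf regular model set} over $G$ is a set $\{\pi(m):m^*+h\in\W\}$, where $\W\subseteq G$ is a compact regular window and no $m^*+h$ lies on its boundary.

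\section{Definitions and preliminary results}

\subsection{Summary of notation}
Put $n=k-d$. We choose linear coordinates in which $E=\R^d\times\{0\}$ and $F=\{0\}\times\R^n$, so that $\Z^k$ becomes a lattice $\Gamma$. The dual of a lattice $\Lambda$ is denoted by $\Lambda^\circ$.

A point of any product $\R^d\times\R^\nu$ is written $x=(x_E,x_I)$. The factors carry Euclidean norms, and we put
\[|x|=\max(|x_E|,|x_I|),\qquad\br{x}=1+|x_I|.\]
For a scalar $L$ and a linear map $b$, we write $L\times b$ for the map $x\mapsto(Lx_E,bx_I)$. Balls $B(e,r)\subseteq\R^d$ are closed. The part of a set $X$ {\bf over} $B(e,r)$ is
\[X[e,r]=\{x\in X:x_E\in B(e,r)\}.\]
We use $\ll$, $\gg$ and $\asymp$ in the sense of Vinogradov.

Our standing assumptions say that $\gamma_E$, $\gamma_I$ and $\xi_E$ are nonzero for all nonzero $\gamma\in\Gamma$ and $\xi\in\Gd$. They imply that $\Gamma_I$ is dense in $\R^n$.

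\subsection{Results from Diophantine approximation}
In our coordinates (D) becomes
\begin{equation}\label{eq.D}
|\gamma_I|\gg|\gamma|^{-\tau}\quad(0\ne\gamma\in\Gamma),\qquad|\xi_E|\gg|\xi|^{-\tau}\quad(0\ne\xi\in\Gd).
\end{equation}
Define
\[\Psi(r)=\min\{|\xi|:0\ne\xi\in\Gd,\ |\xi_E|\le1/r\}.\]
This function is nondecreasing, and $\sum_j1/\Psi(2^j)\asymp\sum_i2^{-i}\#\{j\ge0:\Psi(2^j)\le2^i\}$. It follows that, for any fixed $C>1$,
\begin{equation}\label{eq.B}
\text{(B) holds if and only if}\quad\sum_{j\ge0}1/\Psi(C^j)<\infty.
\end{equation}

We use three standard facts from the geometry of numbers \cite{Cas}. First, lattices of covolume $1$ whose nonzero vectors have length at least $c$ form a compact family, and so do their duals. Second, a symmetric convex body which contains a spanning set of lattice vectors contains $\ll\text{volume}/\text{covolume}$ lattice points. Third, if $\Lambda^\circ$ has no nonzero point with $|x_E|\le1/a$ and $|x_I|\le1/b$, then $\Lambda$ meets every translate of $\{|x_E|\le Ca,\ |x_I|\le Cb\}$. The constants in the last two statements depend only on the dimension. The third fact gives the following.

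\begin{lemma}\label{lem.Trans}
If \eqref{eq.D} holds, then for every $e\in\R^d$ and $H\ge1$ there is $\eta\in\Gd$ with $|\eta_E-e|\le1/H$ and $|\eta_I|\ll H^\tau$.
\end{lemma}

\subsection{Patterns in cut and project sets}
We say that a nonempty set $X\subseteq\Gamma$ is LR if $X_I$ is bounded and there is $C_X\ge1$ such that, for all $r\ge1$ and $e,e'\in\R^d$, some $\gamma\in\Gamma$ satisfies
\begin{equation}\label{eq.LR}
X[e,r]+\gamma=X[e+\gamma_E,r]\quad\text{and}\quad|e+\gamma_E-e'|\le C_Xr.
\end{equation}
After absorbing the shift into the window, a cut and project set is a translate of $X_E$, where $X=\{\gamma\in\Gamma:\gamma_I\in\W\}$. Since $\gamma\mapsto\gamma_E$ is injective, it is an LR Delone set if and only if $X$ is LR. Since $\gamma\mapsto\gamma_I$ is injective, every LR subset $X$ of $\Gamma$ arises in this way, with window $X_I$.

Let $X$ be LR and $\gamma\ne0$. As $X_I$ is bounded and $\gamma_I\ne0$, there is $x\in X$ with $x+\gamma\notin X$. By \eqref{eq.LR},
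\begin{equation}\label{eq.Rep}
\text{such an $x$ lies over every ball of radius $C_X(1+|\gamma_E|)$.}
\end{equation}
The next lemma links repetitivity to small divisors. Write
\[\mathcal O(r)=\{\gamma\in\Gamma:X[0,r]+\gamma=X[\gamma_E,r]\}\]
for the set of occurrences of the central patch.

\begin{lemma}\label{lem.Ret}
Let $X$ be LR. There are constants $r_0,C\ge2$ with the following property. If $0\ne\xi\in\Gd$, $r\ge r_0$ and $Cr|\xi_E|\le1$, then for every $e\in\R^d$ there are $u,u+\gamma\in\mathcal O(r)$ with
\[B(u_E,r)\cup B(u_E+\gamma_E,r)\subseteq B(e,Cr)\quad\text{and}\quad|\xi_I\cdot\gamma_I|\ge1/2.\]
\end{lemma}

\begin{proof}
Choose $r_0$ with $X[0,r_0]\neq\emptyset$. Then $\mathcal O(r)_I$ is bounded, while $\mathcal O(r)_E$ meets every ball of radius $C_Xr$. Since $\xi_E\ne0$, the integer valued function $u\mapsto\xi\cdot u$ is not constant on $\mathcal O(r)$. Any two points of $\mathcal O(r)_E$ are joined within this set by steps of length at most $3C_Xr$. Hence there are $u,u+\gamma\in\mathcal O(r)$ with $|\gamma_E|\le3C_Xr$ and $|\xi\cdot\gamma|\ge1$. If $C\ge6C_X$ then $|\xi_E\cdot\gamma_E|\le1/2$, so $|\xi_I\cdot\gamma_I|\ge1/2$. Finally, apply \eqref{eq.LR} to $X[u_E,(3C_X+1)r]$ to move the pair close to $e$.
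\end{proof}

\section{Towers of lattices}\label{sec.Tow}

A {\bf tower} of ratio $L>2$ consists of lattices $\Lambda_j\subseteq\R^d\times\R^\nu$ and linear maps $b_j:\R^\nu\to\R^\nu$, for $j\ge0$, and a linear map $s_0:\R^n\to\R^\nu$, with the following properties.
\begin{itemize}
\item[(T1)] The $\Lambda_j$ have covolume $1$, and their nonzero vectors are bounded away from $0$, uniformly in $j$.
\item[(T2)] $\|b_j\|\le2$ and $(L\times b_j)\Lambda_j\subseteq\Lambda_{j+1}$.
\item[(T3)] The map $\iota_j=L^j\times(b_{j-1}\cdots b_0s_0)$ takes $\Gd$ isomorphically onto a direct summand of $\Lambda_j$.
\item[(T4)] The sums $\mu(j,m)=\sum_{l\ge j+m}\|b_{l-1}\cdots b_j\|$ are finite. For each $m\ge1$ there are infinitely many multiples $j$ of $m$ for which $\mu(j,m)$ and $\mu(j+m,m)$ are both at most $2^{3-m}$.
\end{itemize}
If $\|b_j\|\le1/2$ for all $j$, then the inequalities in (T4) hold for all $j$. In this section we prove two existence results.

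\begin{prop}\label{prop.B}
If {\rm(B)} holds then there is a tower.
\end{prop}

\begin{prop}\label{prop.D}
If {\rm(D)} holds then there is a tower with $\|b_j\|\le1/2$ for all $j$, in which each $\iota_j$ has a left inverse $L^{-j}\times q_j$ that maps $\Lambda_j$ to $\Gd$ and satisfies $\|q_j\|\le C^{j+1}$, for some constant $C$.
\end{prop}

\subsection{Random extensions}
Put $A=4^k$. Let $p$ be a prime and define $L$ by $L^d=2^{n+2}p$. We take $p$ so large that $L\ge(8A)^{k+2}$. We work in $\R^d\times\R^\nu$ with $2\le K:=d+\nu\le k+2$. Constants in this subsection depend only on $k$.

For integers $t\ge0$ consider the norms
\[\|\xi\|_t=\max(L^t|\xi_E|,A^{-t}|\xi_I|).\]
The unit ball of $\|\cdot\|_t$ has volume $\asymp v_t:=L^{-dt}A^{\nu t}$, and $v_t^{1/K}\le8^{-t}$. For a lattice $\Lambda$ and a subgroup $N$, let
\[\lambda_t(\Lambda,N)=\min_{\xi\in\Lambda\setminus N}\|\xi\|_t,\qquad\Phi(\Lambda,N)=\sum_{t\ge0}\frac{4^t}{\lambda_t(\Lambda,N)},\]
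with $\Phi(\Lambda,\Lambda)=0$. Note that $\lambda_t\ge1/\Phi$ for every $t$. Since $K\ge2$, integrating the distribution function shows that, for a random variable $\lambda\in(0,\infty]$,
\begin{equation}\label{eq.Tail}
\mathbb P(\lambda\le\rho)\ll\rho^Kv_t\ \text{ for all }\rho>0\quad\Longrightarrow\quad\mathbb E(1/\lambda)\ll8^{-t}.
\end{equation}
The next two lemmas hold with a constant $C_0=C_0(k)\ge1$.

\begin{lemma}\label{lem.Add}
Let $M$ be a lattice in $\R^d\times\R^{\nu-1}$, of any covolume, and let $N\leqslant M$. There is a lattice $\Lambda=M\oplus\Z\theta$ of covolume $1$ in $\R^d\times\R^\nu$ with $\Phi(\Lambda,N)\le\Phi(M,N)+C_0$ and
\begin{equation}\label{eq.Gen}
|\xi_E|\gg\br{\xi}^{-k-2}\quad\text{for all }\xi\in\Lambda\setminus M.
\end{equation}
\end{lemma}

\begin{proof}
Let $V$ be the covolume of $M$, and take $\theta=(\beta,1/V)$ with $\beta$ uniformly distributed in a fundamental domain of $M$. For each integer $z\ne0$ the point $z\beta$ is uniformly distributed modulo $M$. The expected number of $\xi\in\Lambda\setminus M$ with $|\xi_E|\le a$ and $|\xi_I|\le b$ is therefore
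\[\ll\sum_{0<|z|\le Vb}a^db^{\nu-1}/V\ll a^db^\nu.\]
By \eqref{eq.Tail} we get $\mathbb E\,\Phi(\Lambda,M)\ll1$, so $\Phi(\Lambda,M)\le C_0$ with probability at least $2/3$. Taking $b=2^i$ and $a=c2^{-i(k+2)}$ with $c$ small, and summing over $i\ge0$, shows that \eqref{eq.Gen} holds with probability at least $2/3$. Finally, $\Phi(\Lambda,N)\le\Phi(M,N)+\Phi(\Lambda,M)$.
\end{proof}

\begin{lemma}\label{lem.Div}
Let $\Lambda=M\oplus\Z\theta$ have covolume $1$, and let $N$ be a direct summand of $M$. Suppose that $|\det b|=2^{-n-2}$ and $\|b^{-1}\|\le A$, and denote images under $L\times b$ by bars. Then there is a lattice $\Lambda'=\bar M\oplus\Z\theta'$ of covolume $1$, containing $\bar\Lambda$ with index $p$, such that
\[\Phi(\Lambda',\bar N)\le\tfrac12\Phi(\Lambda,N)+C_0.\]
\end{lemma}

\begin{proof}
The lattice $\bar\Lambda$ has covolume $p$. Also $\|\bar\xi\|_t\ge\|\xi\|_{t+1}$, so $\Phi(\bar\Lambda,\bar N)\le\Phi(\Lambda,N)/4$. Put $\theta'=(\bar\theta+m)/p$, with $m$ uniformly distributed among representatives of the $p^{K-1}$ classes of $\bar M/p\bar M$. It suffices to prove that, for each $t$,
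\begin{equation}\label{eq.Exp}
\mathbb E\big(1/\lambda_t(\Lambda',\bar N)\big)\le2/\lambda_t(\bar\Lambda,\bar N)+O(8^{-t}).
\end{equation}

Let $u$ be the last successive minimum of $\bar\Lambda$ for $\|\cdot\|_t$. There is a surjective homomorphism $\ell:\bar\Lambda\to\Z$ which vanishes on all vectors of norm less than $u$. Call $m$ exceptional if $p\mid\ell(\bar\theta+m)$. This has probability $1/p$ if $\ell$ is nonzero modulo $p$ on $\bar M$, and probability $0$ otherwise. Multiplication by $p$ maps $\Lambda'\setminus\bar N$ into $\bar\Lambda\setminus\bar N$, so we always have $\lambda_t(\Lambda',\bar N)\ge\lambda_t(\bar\Lambda,\bar N)/p$. The exceptional $m$ therefore contribute at most $1/\lambda_t(\bar\Lambda,\bar N)$ to the expectation.

Suppose that $m$ is not exceptional, and let $\xi\in\Lambda'\setminus\bar\Lambda$. Then
\begin{equation}\label{eq.Cong}
p\xi\in z(\bar\theta+m)+p\bar M\quad\text{for some }z\text{ with }p\nmid z.
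\end{equation}
Hence $\ell(p\xi)\ne0$ and $\|p\xi\|_t\ge u$. If $p\rho\ge u$, then $\bar\Lambda$ has $\ll p^{K-1}\rho^Kv_t$ vectors of norm at most $p\rho$, and each of them has the form \eqref{eq.Cong} for at most one class $m$. So for every $\rho>0$, the probability that $m$ is not exceptional and $\lambda_t(\Lambda',\bar\Lambda)\le\rho$ is $\ll\rho^Kv_t$. Since
\[1/\lambda_t(\Lambda',\bar N)\le1/\lambda_t(\bar\Lambda,\bar N)+1/\lambda_t(\Lambda',\bar\Lambda),\]
\eqref{eq.Exp} now follows from \eqref{eq.Tail}.
\end{proof}

\subsection{Proof of Proposition \ref{prop.B}}
By \eqref{eq.B} we can choose integers $l_1<l_2<\cdots$, with $i!\mid l_i$, such that $\sum_{l>l_i}1/\Psi(2^l)\le1/(i+1)!$. Put $a_l=1/\Psi(2^l)$, except that we add $1/i!$ when $l=l_i$, and define
\[\epsilon_j=\sum_{l\ge0}2^{-|j-l|}a_l.\]
Then $\sum\epsilon_j<\infty$, $\epsilon_j\ge1/\Psi(2^j)$, and $\rho_j:=\epsilon_{j+1}/\epsilon_j\in[1/2,2]$. Separating the terms with $l\le l_i$ from the others gives, for $j\ge l_i$,
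\[\epsilon_j=2^{l_i-j}\epsilon'+\epsilon_j'',\quad\text{where}\quad\epsilon'\ge\frac1{i!},\quad\epsilon_j''\ge0,\quad\sum_{j\ge l_i}\epsilon''_j\ll\frac1{(i+1)!}.\]
Consequently, for fixed $m$ and for $j\in\{l_i,l_i+m\}$,
\begin{equation}\label{eq.Bump}
\sum_{l\ge j+m}\epsilon_l/\epsilon_j\le2^{1-m}+o(1)\quad\text{as }i\to\infty.
\end{equation}

Take $\nu=n+1$ and $s_0(y)=(\epsilon_0y,0)$. Let $b_j$ multiply $\R^n$ by $\rho_j$ and the last coordinate by $2^{-n-2}\rho_j^{-n}\in[1/A,1/4]$. Then $\|b_{l-1}\cdots b_j\|\le\max(\epsilon_l/\epsilon_j,4^{j-l})$, so (T4) follows from \eqref{eq.Bump}.

Construct $\Lambda_0$ by Lemma \ref{lem.Add}, and the later $\Lambda_j$ by Lemma \ref{lem.Div}, always with $M=N=\iota_j\Gd$. Then (T2) and (T3) hold, and $\Phi(\Lambda_j,\iota_j\Gd)\le2C_0$. To prove (T1) it remains to consider the vectors $\iota_j\xi=(L^j\xi_E,\epsilon_j\xi_I,0)$ with $0\ne\xi\in\Gd$. If $L^j|\xi_E|$ is smaller than both $1$ and the length of the shortest nonzero vector of $\Gd$, then $|\xi_I|=|\xi|\ge\Psi(2^j)$, and so $\epsilon_j|\xi_I|\ge1$. This completes the proof.

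\subsection{Proof of Proposition \ref{prop.D}}
We may assume that $\tau\ge k+2$ in \eqref{eq.D}. Put $\sigma=4\tau^3$, and take $p$ so large that also $L\ge8(16A)^\sigma$. This choice ensures that
\begin{equation}\label{eq.Far}
\br\xi\ge2\ \text{ and }\ |\xi_E|\ge\br\xi^{-\sigma}\quad\Longrightarrow\quad\|\xi\|_t\ge8^t\ \text{ for all }t.
\end{equation}
Indeed, if $\br\xi\ge2(8A)^t$ then $A^{-t}|\xi_I|\ge8^t$. Otherwise $t\ge1$ and $\br\xi\le(16A)^t$, so that $L^t|\xi_E|\ge8^t$. The same computation, with \eqref{eq.D}, shows that $\Phi(\Gd,0)<\infty$.

Let $\nu=n+2$, $C_1=2C_0+1$ and $c_1=1/(4C_1)$. We build the tower in stages. A stage beginning at time $j$ starts from a lattice
\begin{equation}\label{eq.Start}
M=\iota_j\Gd\oplus\Z\kappa\subseteq\R^d\times\R^{n+1},\quad\text{with}\quad\kappa_E=0,\quad|\kappa|\ge\Phi(M,\Z\kappa)+C_0.
\end{equation}
For the first stage $j=0$, the map $s_0$ is the inclusion, and $\kappa$ is a long vector along the extra coordinate axis. Each stage has four steps.

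\smallskip\noindent{\it Step 1: adding a frequency.}
Construct $\Lambda_j\supseteq M$ by Lemma \ref{lem.Add}, with $N=\Z\kappa$. Define $T\ge1$ by $c_1\le2^{-T}|\kappa|<2c_1$, and put $j'=j+T$. Apply Lemma \ref{lem.Div} $T$ times, with $b$ equal to half the identity and with the successive images of $M$ and $\Z\kappa$, to obtain $\Lambda_{j+1},\ldots,\Lambda_{j'}$. Throughout, the value of $\Phi$ is at most $\Phi(M,\Z\kappa)+3C_0$, and the image of $\kappa$ has length at least $c_1$. At time $j'$ the value of $\Phi$ is at most $C_1$, by \eqref{eq.Start}.

\smallskip\noindent{\it Step 2: removing $\kappa$.}
Project $\Lambda_{j'}$ orthogonally along $\kappa$, and identify the image isometrically with a lattice $\Lambda'\subseteq\R^d\times\R^{n+1}$, of covolume $\asymp1$. Every nonzero $\xi\in\Lambda'$ lifts to a vector with the same physical part and with internal part of length at most $|\xi_I|+c_1$. Each $\lambda_t$ was at least $4c_1$ and has dropped by at most $c_1$, so
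\begin{equation}\label{eq.Proj}
\Phi(\Lambda',0)\le2C_1.
\end{equation}

Write $\Lambda'=\iota\Gd\oplus\Z\theta$, where $\iota$ is the induced embedding of $\Gd$. Let $z(\xi)$ be the coefficient of $\theta$ in $\xi$. It extends to a linear form which depends only on $\xi_I$. We claim that if $C$ is a large constant, independent of the stage, and $Q=C^{j'}$, then for all $\zeta\in\Gd$ and nonzero $\xi\in\Lambda'$,
\begin{equation}\label{eq.Q}
L^{j'},|\theta|\le Q,\qquad|\zeta|\le Q|\iota\zeta|,\qquad|z(\xi)|\le Q|\xi_I|,\qquad|\xi_E|\ge Q^{-1}\br\xi^{-\tau}.
\end{equation}

We have $\|\iota\|\ll L^{j'}$, and by \eqref{eq.Proj} the $k$-dimensional covolume of $\iota\Gd$ is $\gg1$. This bounds the inverse of $\iota$, the norm of $z$, and the distance from $\theta$ to the span of $\iota\Gd$, exponentially in $j'$. After reducing $\theta$ modulo $\iota\Gd$ we obtain all but the last inequality. For $\xi\in\iota\Gd$ the last one follows from \eqref{eq.D} and the bound on the inverse of $\iota$. For other $\xi$, take the lift above and multiply it by $p^T$. The result is the image of a vector of $\Lambda_j\setminus M$, with physical part $(p/L)^T\xi_E$ and internal part of length at most $(2p)^T\br\xi$. Now \eqref{eq.Gen} applies, and the claim is proved. Since we may enlarge $C$, we can assume below that $Q$ exceeds any constant depending only on $\Gamma$ and $\tau$.

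\smallskip\noindent{\it Step 3: moving the new frequency into $\Gd$.}
By Lemma \ref{lem.Trans} there is $\eta\in\Gd$ such that $w=L^{j'}\eta_E-\theta_E$ satisfies
\[|w|\le Q^{-\tau-4},\qquad|\eta|\le Q^{\tau(\tau+5)+2}.\]
Let $M'$ be the image of $\Lambda'$ under the shear $\xi\mapsto\tilde\xi=\xi+z(\xi)(w,0)$. Then
\[M'=\iota\Gd\oplus\Z\kappa',\quad\text{where }\kappa'=\tilde\theta-\iota\eta\ \text{ and }\ \kappa'_E=0.\]
The vectors of $M'$ with zero physical part are exactly the multiples of $\kappa'$.

If $\xi\ne0$ and $\br\xi\le Q$, then $|z(\xi)w|\le Q^{-\tau-2}\le|\xi_E|/2$ by \eqref{eq.Q}. So $\tilde\xi_E\ne0$ and $\|\tilde\xi\|_t\ge\|\xi\|_t/2$ for all $t$. In particular $\br{\kappa'}>Q$.

Now let $\br\xi>Q$ and $0<|\tilde\xi_E|\le1$, and write $\tilde\xi=\iota\zeta+z\tilde\theta$. By \eqref{eq.Q} we have $|z|\le Q\br\xi$ and $|\zeta|\le3Q^3\br\xi$, whence $|\zeta+z\eta|\le\br\xi^{\tau(\tau+5)+5}$. Since $\tilde\xi_E=L^{j'}(\zeta+z\eta)_E$, \eqref{eq.D} gives $|\tilde\xi_E|\ge\br\xi^{-\sigma}$. This bound is trivial if $|\tilde\xi_E|>1$. From \eqref{eq.Far} and \eqref{eq.Proj} we conclude that
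\begin{equation}\label{eq.Next}
\Phi(M',\Z\kappa')\le2\Phi(\Lambda',0)+2\le4C_1+2.
\end{equation}
Thus $M'$ satisfies \eqref{eq.Start}, with $\iota_{j'}=\iota$, and we use it to begin the next stage at time $j'$. The lattice $\Lambda_{j'}$ of Step 1 is discarded. We set $b_l$ equal to half the identity for $j\le l<j'-1$, and $b_{j'-1}$ equal to half the projection of Step 2, followed by the inclusion $\R^{n+1}\subseteq\R^{n+2}$.

\smallskip\noindent{\it Step 4: correcting the stage.}
For $j\le l<j'$ replace $\Lambda_l$ by its image under the shear
\[\xi\mapsto\xi+L^{l-j'}z(\xi')(w,0),\]
where $\xi'$ is the image of $\xi$ in $\Lambda'$. These shears have determinant $1$, and they move $\xi$ by at most $Q|w||\xi|\le|\xi|/2$. They fix the images of $M$ pointwise, so the link with the previous stage is unaffected. The maps $L\times b_l$ intertwine them with each other and with the shear of Step 3. In particular the corrected $\Lambda_{j'-1}$ maps into $M'$.

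\smallskip
This completes the construction. Properties (T2), (T3) and (T4) are clear, and (T1) follows from Steps 1 and 4 and the uniform bound \eqref{eq.Next}.

It remains to define the left inverses. We have $|\kappa'|\le Q^{O(1)}$, so a stage beginning at time $j'$ lasts $O(j')$ steps. Hence $j'\ll j+1$ for every stage. The isomorphism $\Gd\times\Z\to M'$ given by $\iota$ and $\kappa'$ extends to a linear map which respects the physical and internal factors, with norm $Q^{O(1)}$ and determinant $\asymp1$. Its inverse therefore has norm $Q^{O(1)}$. For $j\le l<j'$, compose the map $\Lambda_l\to M'$ with this inverse and with the projection to $\Gd$. The result is a left inverse $L^{-l}\times q_l$ of $\iota_l$, and $\log\|q_l\|\le O(j')=O(l+1)$. Proposition \ref{prop.D} is proved.

\section{Linearly repetitive sets from towers}\label{sec.Geo}

Fix a tower, let $m$ be a large integer, and put
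\[R=L^m,\quad\Gamma_j=\Lambda_{jm}^\circ,\quad g_j=(b_{(j+1)m-1}\cdots b_{jm})^{\mathsf T},\quad\pi_j=\iota_{jm}^{\mathsf T},\quad\mu_j=\mu(jm,m).\]
Then $R\times g_j$ maps $\Gamma_{j+1}$ into $\Gamma_j$, and
\begin{equation}\label{eq.g}
\|g_j\|\le2^m,\qquad\sum_{l>j}\|g_j\cdots g_{l-1}\|\le\mu_j.
\end{equation}
By (T3), $\pi_j$ maps $\Gamma_j$ onto $\Gamma$. It multiplies physical parts by $R^j$, and $\pi_{j+1}=\pi_j\circ(R\times g_j)$.

By (T1) the $\Gamma_j$ lie in a compact family. After scaling them and $\Gamma$ by one constant, we may assume that every point of $\R^d\times\R^\nu$ is within distance $1$ of each $\Gamma_j$. The constants $N_0$, $D$ and $\delta$ below depend only on the compact family, and $m$ is chosen after them.

\subsection{A substitution rule}
For a function $\varphi:\R^d\to\R^\nu$ put
\[S_j(\varphi,t)=\{x\in\Gamma_j:|x_I-\varphi(x_E)|\le t\}.\]
We call $X\subseteq\Gamma_j$ {\bf flat}, with {\bf guide} $\varphi$, if $\varphi$ is $(1/100)$-Lipschitz and
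\[S_j(\varphi,2)\subseteq X\subseteq S_j(\varphi,20).\]
Over every unit ball a flat set has at least one point, and at most a bounded number $N_0$ of points. With $\chi(e)=\max(0,2-|e|)$, define its local average by
\[\bar X(e)=\sum_{x\in X}\chi(x_E-e)\,x_I\Big/\sum_{x\in X}\chi(x_E-e).\]
The denominator is at least $1$, and each $x_I$ which contributes is within $21$ of $\varphi(e)$. Hence $|\bar X-\varphi|\le21$, and $\bar X$ has Lipschitz constant $O(N_0)$.

A {\bf pattern} at level $j$ is a set $P$ with
\[\{x\in\Gamma_j:|x_E|\le5,\ |x_I|\le4\}\subseteq P\subseteq\{x\in\Gamma_j:|x_E|\le5,\ |x_I|\le15\}.\]
We surround it by a standard collar, putting
\[P^+=P\cup\{x\in\Gamma_j:5<|x_E|\le15,\ |x_I|\le10\}.\]
The number of patterns is bounded. So there is a constant $D$ such that, at each level, we can fix points $e_P\in B(0,D)$, one for each pattern, at mutual distances at least $50$. We also fix numbers $t_j\in[9,10]$, to be specified below.

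Let $X\subseteq\Gamma_{j+1}$ be flat. Call $a\in X$ an {\bf anchor} if no lexicographically larger $a'\in X$ has $R|a'_E-a_E|\le2D+50$. Distinct anchors satisfy $R|a'_E-a_E|>2D+50$. Suppose that $R\ge N_0(2D+50)$. Starting at any point of $X$ and repeatedly passing to such a larger point, we reach an anchor in fewer than $N_0$ steps, since otherwise there would be $N_0+1$ points over a unit ball. So there is an anchor over every ball of radius $2$.

We define a set $\mathcal R_j(X)\subseteq\Gamma_j$ as follows. Let
\[\varphi'(e)=g_j\bar X(e/R).\]
This function is $(1/100)$-Lipschitz for large $m$, by \eqref{eq.g} and because $L>2$. Begin with the set $S_j(\varphi',t_j)$. For each anchor $a$ and each pattern $P$ at level $j$, put $e=Ra_E+e_P$, and let $y$ be the lexicographically first point of $\Gamma_j$ within distance $1$ of $(e,\varphi'(e))$. Replace the part of our set over $B(y_E,15)$ by $y+P^+$. We call $B(y_E,15)$ a {\bf site} and $B(y_E,5)$ its {\bf core}. The sites are disjoint, so the result $\mathcal R_j(X)$ is well defined.

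\begin{lemma}\label{lem.Rule}
If $m$ is large, then the following hold for every flat $X\subseteq\Gamma_{j+1}$, with $X'=\mathcal R_j(X)$.
\begin{itemize}
\item[(i)] $X'$ is flat, with guide $\varphi'$.
\item[(ii)] $\mathcal R_j(X+\gamma)=X'+(R\times g_j)\gamma$ for all $\gamma\in\Gamma_{j+1}$, and $X'[e,r]$ depends only on $X[e/R,\,r/R+5/2]$.
\item[(iii)] For all $e,e'\in\R^d$ there is $\gamma\in\Gamma_j$ with $X'[e,4]+\gamma=X'[e+\gamma_E,4]$ and $|e+\gamma_E-e'|\le3R$.
\end{itemize}
\end{lemma}

\begin{proof}
On the site belonging to $y$ we have $|\varphi'-y_I|\le2$. This proves (i). It also shows that, outside the cores, $X'$ lies between $S_j(\varphi',8)$ and $S_j(\varphi',12)$.

Every step of the construction commutes with translations. Whether $x$ belongs to $X'$ depends only on the values of $\varphi'$ on $B(x_E,16)$ and on the anchors with $|Ra_E-x_E|\le D+16$. For large $R$ these are determined by $X[x_E/R,5/2]$, which proves (ii).

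Every set $P^+$ is planted near every anchor. For large $R$ it therefore fills a site within distance $3R-15$ of $e'$. Choose $x\in\Gamma_j$ within distance $1$ of $(e,\varphi'(e))$, so that $B(e,4)\subseteq B(x_E,5)$. If $B(x_E,5)$ meets a core, then it lies in the corresponding site, and (iii) follows. If it meets no core then, since $|\varphi'-x_I|\le2$ on this ball, the first paragraph shows that $X'[x_E,5]-x$ is a pattern. Again (iii) follows.
\end{proof}

\subsection{The limit set}
The number of $x\in\Gamma_j$ with $|x_I|\le11$ over a ball of radius $4$ is bounded. Hence there is a constant $0<\delta\le1/21$ such that, for any $j$ and any such ball, some $t\in[9,10]$ differs by more than $25\delta$ from $|x_I|$, for all $x\in\Gamma_j$ over the ball. We take $m$ so large that $2^{3-m}\le\delta$, and we call $j$ {\bf stable} if $\mu_j,\mu_{j+1}\le\delta$. By (T4) infinitely many $j$ are stable. For the tower of Proposition \ref{prop.D} every $j$ is stable.

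Only boundedly many $x\in\Gamma_{j+1}$ have $|x_E|\le2$ and $|x_I|\le25$. So for large $R$ we can choose $e_j\in B(0,R)$ with
\begin{equation}\label{eq.ej}
|e_j-Rx_E|>D+20\quad\text{for all }x\in\Gamma_{j+1}\text{ with }|x_I|\le25.
\end{equation}
We now specify $t_j\in[9,10]$ so that
\begin{equation}\label{eq.tj}
\big||x_I|-t_j\big|>25\delta\quad\text{for all }x\in\Gamma_j[e_j,4].
\end{equation}
For $\gamma\in\Gamma$ put $|\gamma|_j=\min\{|x_I|:x\in\Gamma_j,\ \pi_jx=\gamma\}$.

\begin{prop}\label{prop.X}
There is an LR set $X\subseteq\Gamma$ with the following property. If $j$ is stable, and $x,\gamma\in\Gamma$ satisfy $x_E\in B(R^je_j,R^j)$ and $|\gamma|_{j+1}\le4$, then $x\in X$ if and only if $x+\gamma\in X$.
\end{prop}

\begin{proof}
Start at a level $J$ with $X_J=S_J(0,10)$, and put $X_j=\mathcal R_j(X_{j+1})$ for $j<J$. The guides satisfy $\varphi_j(e)=g_j(\varphi_{j+1}(e/R)+v)$ with $|v|\le21$. Iterating this and using \eqref{eq.g} gives
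\begin{equation}\label{eq.Strip}
|\varphi_j|\le21\mu_j,\qquad X_j\subseteq\{x:|x_I|\le20+21\mu_j\}.
\end{equation}
Let $J\to\infty$ along a subsequence on which every $X_j$ is eventually constant over every ball. Since the rules are local, we obtain flat sets $X_j$, for all $j\ge0$, which satisfy \eqref{eq.Strip} and $X_j=\mathcal R_j(X_{j+1})$. Put $X=\pi_0X_0$. Then $X_I$ is bounded.

Apply Lemma \ref{lem.Rule}(ii) $j$ times. Since $1+\frac52(1+R^{-1}+\cdots)\le4$, we find that for $\gamma'\in\Gamma_j$ and $\gamma=\pi_j\gamma'$,
\begin{equation}\label{eq.Down}
X_j[e,4]+\gamma'=X_j[e+\gamma'_E,4]\quad\Longrightarrow\quad X[R^je,R^j]+\gamma=X[R^je+\gamma_E,R^j].
\end{equation}
By Lemma \ref{lem.Rule}(iii), each patch of $X$ of radius $R^j$ recurs within distance $3R^{j+1}$ of every point. So $X$ is LR, with $C_X=3R^2$.

Now let $j$ be stable and $|\gamma|_{j+1}\le4$. Write $\gamma=\pi_{j+1}\gamma''$ with $|\gamma''_I|\le4$, and put $\gamma'=(R\times g_j)\gamma''$, so that $|\gamma'_I|\le4\delta$. By \eqref{eq.Strip}, every $a\in X_{j+1}$ has $|(a-\gamma'')_I|\le25$. So by \eqref{eq.ej} the ball $B(e_j+\gamma'_E,4)$ meets no site, and over this ball $X_j$ agrees with $S_j(\varphi_j,t_j)$. As $|\varphi_j|\le21\delta$, \eqref{eq.tj} shows that for $x\in\Gamma_j[e_j,4]$,
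\[x+\gamma'\in X_j\quad\text{if and only if}\quad|x_I|\le t_j.\]
The same holds with $\gamma'=0$. Thus the hypothesis of \eqref{eq.Down} holds for $e=e_j$, and its conclusion is the required property.
\end{proof}

\subsection{The window}
The kernel $N_j$ of $\pi_j:\Gamma_j\to\Gamma$ is a lattice in the kernel of the linear map $\pi_j$, which is a subspace of $\R^\nu$. So $G_j=\R^\nu/N_j$ maps onto $F$, with a torus as kernel. Sending $\pi_jx$ to $x_I+N_j$ defines a homomorphism $\Gamma\to G_j$. Let $\gamma\mapsto\gamma^*$ be the resulting map to $\prod_jG_j$, and let $G$ be the closure of its image. All coordinates of a point of $G$ have the same image in $F$, so $G$ is a compact extension of $F$.

For $h\in G$ let $|h|_j$ be the quotient norm of its $j$th coordinate, so that $|\gamma^*|_j=|\gamma|_j$. The sets $U_j(\rho)=\{h:|h|_j\le\rho\}$ are compact neighborhoods of $0$, and
\begin{equation}\label{eq.Mono}
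|h|_j\le\|g_j\cdots g_{l-1}\|\,|h|_l\quad\text{for }l>j.
\end{equation}
Since $\Gamma_j$ comes within distance $1$ of every point, for all $e\in\R^d$ and $h\in G$ there is $\gamma\in\Gamma$ with
\begin{equation}\label{eq.Cov}
|\gamma_E-e|\le R^j\quad\text{and}\quad|\gamma^*-h|_j\le1.
\end{equation}

Let $X$ be as in Proposition \ref{prop.X}. Let $W_1$ and $W_2$ be the closures of $X^*$ and $(\Gamma\setminus X)^*$, so that $W_1$ is compact and $W_1\cup W_2=G$. Put
\[Z=W_1\cap W_2,\qquad Z_j=Z+U_j(2),\qquad\W=\overline{G\setminus W_2}\subseteq W_1.\]
Outside $Z$ the indicator function of $\W$ is locally constant, and its value at $\gamma^*$ records whether $\gamma\in X$. In particular $\partial\W\subseteq Z$.

\begin{prop}\label{prop.W}
There is $c>0$ such that, for Haar measure on $G$ and all stable $j$,
\begin{equation}\label{eq.Por}
\vol Z_{j+1}\le(1-c)\vol Z_j.
\end{equation}
The window $\W$ is regular, and $X_h=\{\gamma\in\Gamma:\gamma^*+h\in\W\}$ is LR whenever no $\gamma^*+h$ lies on $\partial\W$.
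\end{prop}

\begin{proof}
Let $j$ be stable. Then $|\cdot|_j\le|\cdot|_{j+1}$, so $Z_{j+1}\subseteq Z_j$. Given $h\in Z_j$, choose $h'\in Z$ with $|h-h'|_j\le2$. By \eqref{eq.Cov} there is $x\in\Gamma$ with $x_E\in B(R^je_j,R^j)$ and $|x^*-h'|_j\le1$. By Proposition \ref{prop.X}, the open set $\{y:|y-x^*|_{j+1}<4\}$ misses one of $X^*$ and $(\Gamma\setminus X)^*$, and so it misses $Z$. Therefore
\[x^*+U_{j+1}(1)\subseteq(Z_j\setminus Z_{j+1})\cap(h+U_j(4)).\]
Integrating the measure of the right hand side over $h\in Z_j$ and using Fubini's theorem gives
\[\vol Z_j\cdot\vol U_{j+1}(1)\le\vol(Z_j\setminus Z_{j+1})\cdot\vol U_j(4).\]
By \eqref{eq.Cov}, $U_j(4)$ is covered by the sets $\gamma^*+U_{j+1}(1)$ with $|\gamma_E|\le R^{j+1}$ and $|\gamma|_j\le5$. These $\gamma$ come from points of $\Gamma_j$ with $|x_E|\le R$ and $|x_I|\le5$, so there are $O(R^d)$ of them. This proves \eqref{eq.Por}.

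By \eqref{eq.g} and \eqref{eq.Mono}, every neighborhood of $0$ contains $U_j(2)$ for all large $j$. Hence $\vol Z_j\to\vol Z$. As infinitely many $j$ are stable, \eqref{eq.Por} forces $\vol Z=0$.

It follows that for a dense set of $h$, no $\gamma^*+h$ lies in $Z$. For such $h$, and over any given ball, $X_h$ agrees with $X-\gamma$ as soon as $\gamma^*$ is close enough to $h$. Each instance of \eqref{eq.LR} concerns only a bounded region, so $X_h$ is LR with the constant $C_X$. In particular $\W$ is nonempty, and hence regular. If we only know that no $\gamma^*+h$ lies on $\partial\W$, then over any given ball $X_h$ agrees with $X_{h'}$ for all $h'$ close to $h$, and the conclusion is the same.
\end{proof}

\section{Proof of Theorem \ref{thm.D}}

\subsection{Sufficiency}
Apply Section \ref{sec.Geo} to the tower of Proposition \ref{prop.D}. Transposing the left inverse of $\iota_{jm}$ gives a right inverse $\gamma\mapsto(R^{-j}\gamma_E,q_{jm}^{\mathsf T}\gamma_I)$ of $\pi_j:\Gamma_j\to\Gamma$. So the $j$th coordinate of $\gamma^*$ is $q_{jm}^{\mathsf T}\gamma_I+N_j$, which is a continuous function of $\gamma_I$. It follows that $G=F$, and that $|y|_j\le C^{j+1}|y|$ for all $y\in F$, with a new constant $C>1$.

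Thus $Z_j$ contains the Euclidean $C^{-j-1}$-neighborhood of $\partial\W$. Every $j$ is stable, so by \eqref{eq.Por} this neighborhood has volume $\ll(1-c)^j$. Hence $\partial\W$ has upper box dimension less than $n$. By Proposition \ref{prop.W}, the window is regular and all regular shifts give LR sets.

For the last assertion, run the construction starting from level $i$, with $\pi_iX_i$ in place of $\pi_0X_0$. This amounts to rescaling the physical space. The internal part of $\pi_i$ has norm at most $2^{-im}$, so we obtain windows of arbitrarily small diameter. Given a compact set inside a nonempty open set, we can cover it by a finite union of $\Gamma_I$-translates of such a window, without leaving the open set. The union is regular and its boundary has upper box dimension less than $n$. The sum of an LR set and a nonempty finite subset of $\Gamma$ is LR, so the union gives LR sets, with a uniform constant, for a dense set of shifts. As above, it then does so for all regular shifts.

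\subsection{Necessity}
Suppose that $X=\{\gamma\in\Gamma:\gamma_I\in\W\}$ is LR and that $\partial\W$ has upper box dimension less than $n$. Then $\W$ is Jordan measurable, and for some $0<\epsilon\le1$,
\begin{equation}\label{eq.Hol}
\vol\big(\W\,\triangle\,(\W+y)\big)\ll|y|^\epsilon\quad(y\in F).
\end{equation}
The action of $E$ on the torus $\mathbb T=\R^k/\Gamma$ is uniquely ergodic, so averages of a Riemann integrable function over large balls in an orbit converge to its integral.

Let $0\ne\gamma\in\Gamma$. The points $x\in X$ with $x+\gamma\notin X$ have density $\ll|\gamma_I|^\epsilon$ by \eqref{eq.Hol}, and density $\gg(1+|\gamma_E|)^{-d}$ by \eqref{eq.Rep}. This proves the first half of \eqref{eq.D}.

For the second half, fix $0\neq\xi\in\Gd$. We will show that a very small $\xi_E$ forces the existence of other small divisors at all intermediate scales, and that there is no room for these. Constants below do not depend on $\xi$. Let $r_0$ and $C$ be as in Lemma \ref{lem.Ret}, with $r_0$ large, and suppose that
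\begin{equation}\label{eq.Range}
r_0\le r\le1/(2C|\xi_E|).
\end{equation}
Fix a smooth function $\psi\ge0$ on $\R^d$, supported in $B(0,1)$ and positive on $B(0,1/2)$, and put
\[U(e)=r^{-d}\sum_{x\in X}\psi\Big(\frac{x_E-e}r\Big)\,\xi_I\cdot x_I.\]
Given $e$, let $u$ and $\gamma$ be provided by Lemma \ref{lem.Ret} for the radius $2r$. For all $e'\in B(u_E,r)$,
\[|U(e'+\gamma_E)-U(e')|=|\xi_I\cdot\gamma_I|\,r^{-d}\sum_{x\in X}\psi\Big(\frac{x_E-e'}r\Big)\gg1.\]
Write the difference as an integral of $\nabla U$ along a segment, and integrate over $e'$. We find that the mean of $r|\nabla U|$ over every ball $B(e,2Cr)$ is $\gg1$.

For $f\in L^1(F)$ define a vector valued function on $\mathbb T$ by
\[\mathcal Pf(y)=r^{-d}\sum_{x\in\Gamma+y}(\nabla\psi)(x_E/r)\,f(x_I).\]
Unfolding the sum gives $\|\mathcal Pf\|_1\ll\|f\|_1$. Take $f(y)=(\xi_I\cdot y)1_\W(y)$. Then $\mathcal Pf$ is Riemann integrable and $r\nabla U(e)=-\mathcal Pf(-e,0)$, so
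\begin{equation}\label{eq.Low}
\|\mathcal Pf\|_1\gg1.
\end{equation}

Fix a Schwartz function $\phi$ on $F$ with integral $1$ and with $\hat\phi$ supported in the unit ball. For $H\ge2$ let $f_H$ be the convolution of $f$ with $H^n\phi(H\,\cdot)$. By \eqref{eq.Hol} we have $\|f-f_H\|_1\ll|\xi|H^{-\epsilon}$. Bounding $\mathcal Pf_H$ by the sum of its Fourier coefficients gives
\begin{equation}\label{eq.Up}
\|\mathcal Pf\|_1\ll|\xi|H^{-\epsilon}+|\xi|\sum_{\eta\in\Gd,\ |\eta_I|\le H}|r\eta_E|\,|\hat\psi(r\eta_E)|.
\end{equation}
The number of terms with $|r\eta_E|\le t$ is $\ll H^n(1+t)^d$. So the terms with $|r\eta_E|<H^{-n-1}$ add up to $O(1/H)$. By the rapid decay of $\hat\psi$, so do those with $|r\eta_E|>H^{n+1}$. Now take $H=C'|\xi|^{1/\epsilon}$, with $C'$ a large constant. Comparing \eqref{eq.Low} with \eqref{eq.Up} shows that, for every $r$ in the range \eqref{eq.Range}, there is $\eta\in\Gd$ with
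\begin{equation}\label{eq.Eta}
|\eta_I|\le H\quad\text{and}\quad H^{-n-1}\le r|\eta_E|\le H^{n+1}.
\end{equation}

Suppose that the numbers $r_i=H^{(3k+1)i}$, for $1\le i\le k+1$, all lie in this range, and let $\eta^{(i)}$ be the corresponding vectors. They have length at most $H$, so by Cramer's rule they satisfy a nontrivial linear relation with integer coefficients $\ll H^k$. Let $i$ be the first index which occurs in it. Then $i\le k$, and \eqref{eq.Eta} gives
\[H^{-n-1}/r_i\le|\eta^{(i)}_E|\ll H^{k+n+1}/r_{i+1}.\]
Thus $H^{3k+1}\ll H^{k+2n+2}\le H^{3k}$, which is false for large $C'$. Therefore $1/(2C|\xi_E|)<H^{(3k+1)(k+1)}$. This is the second half of \eqref{eq.D}, and the proof of Theorem \ref{thm.D} is complete.

\section{Proof of Theorem \ref{thm.B}}\label{sec.B}

If (B) holds, then Propositions \ref{prop.B} and \ref{prop.W} give an LR regular model set $(X_h)_E$ over a compact extension of $F$. It is a cut and project set with the bounded window $(X_h)_I$.

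Conversely, let $X\subseteq\Gamma$ be LR. Take $r_0$ and $C$ from Lemma \ref{lem.Ret}, and put $r_j=C^jr_0$. Apply that lemma with $r=r_j$, with $e=0$, and with a vector $\xi$ which attains $\Psi(r_{j+1})$. We obtain two occurrences $u_j$ and $u_j+\gamma_j$ of $X[0,r_j]$ inside $X[0,r_{j+1}]$. Hence
\begin{equation}\label{eq.Nest}
\mathcal O(r_j)\supseteq\mathcal O(r_{j+1})+\{u_j,u_j+\gamma_j\},\qquad v_j:=|(\gamma_j)_I|\ge\frac1{2\Psi(r_{j+1})}.
\end{equation}
Let $w_j$ be the sum of the widths of the bounded set $\mathcal O(r_j)_I$ in the $n$ coordinate directions. Widths add under sums of sets, so $w_j\ge w_{j+1}+v_j$. Therefore $\sum v_j\le w_0<\infty$, and (B) follows from \eqref{eq.B}. This proves Theorem \ref{thm.B}.

\begin{proof}[Proof of Corollary \ref{cor.Rot}]
Minimality implies that $E=\R(1,\alpha)\subseteq\R^{1+n}$ satisfies our standing assumptions.

Suppose that $f$ is a factor map from a linearly recurrent subshift $(\Omega,T)$ to the translation. Since $\Omega$ is totally disconnected, $f$ has a continuous lift $\tilde f:\Omega\to\R^n$. The function $c=\alpha+\tilde f-\tilde f\circ T$ takes values in $\Z^n$, so it depends on finitely many symbols. Let $c_t$, for $t\in\Z$, be its Birkhoff sums at some point. Then $c_t=t\alpha+O(1)$, and $\{(t,c_t):t\in\Z\}$ is an LR subset of $\Z^{1+n}$. So (B) holds.

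Conversely, if (B) holds then there is an LR set $X\subseteq\Z^{1+n}$. Let $x(t)$ be its lexicographically first point with first coordinate at least $t$. The sequence $x(t+1)-x(t)$ takes finitely many values and is determined locally by $X$, so its orbit closure $(\Omega,T)$ is linearly recurrent. Let $c:\Omega\to\Z^n$ read the last $n$ coordinates of the symbol at the origin. The Birkhoff sums of $\alpha-c$ are bounded. By the Gottschalk--Hedlund theorem \cite{GH}, $\alpha-c=\tilde f\circ T-\tilde f$ for a continuous function $\tilde f$. Its reduction modulo $\Z^n$ is the required factor map.
\end{proof}

\section{Examples}\label{sec.Ex}

\subsection{Explicit physical spaces}
If $E$ satisfies our standing assumptions and has a basis with algebraic coordinates, then Liouville's inequality gives (D). So Theorem \ref{thm.D} applies to all algebraic physical spaces. This includes lines of slope $\sqrt[3]2$, for which it is unknown whether the Sturmian sequence is LR. The theorem also applies to the slope $e$, whose partial quotients are unbounded, so that its Sturmian sequence is not LR.

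The slope $\sum_j10^{-j!}$ is a Liouville number and also a Brjuno number. It carries an LR cut and project set with pure point diffraction, but none whose window has boundary of upper box dimension less than $1$. The slopes which are not Brjuno numbers form a residual set, and for them no cut and project set contains an LR Delone subset.

\subsection{A Brjuno slope with no closed window}
Our last example shows that the compact extension in Theorem \ref{thm.B} is needed.

\begin{prop}
Let $E\subseteq\R^2$ be a line whose slope has partial quotients $a_{i+1}=\lceil\exp(q_i/i^2)\rceil$ for $i\ge1$, where the $q_i$ are the denominators of its convergents. Then $E$ satisfies {\rm(B)}, but no closed window in $F$ gives an LR set.
\end{prop}

\begin{proof}
We have $\log q_{i+1}\asymp q_i/i^2$, so (B) holds. Suppose that $X$ is LR and has a closed window, and use the notation of \eqref{eq.Nest}. By exchanging the two occurrences we may assume that $(\gamma_l)_I=v_l>0$.

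We have $\Psi(r)\ll q_i$ for $r\le cq_{i+1}$, with some constant $c>0$. Given a large $N$, take the least $i$ for which $\log q_{i+1}$ exceeds a suitable constant multiple of $N$. Then $i\ll\log N$, and
\[\sum_{l\ge N}\frac1{\Psi(r_{l+1})}\gg\frac{\log q_{i+1}}{q_i}\gg N^{-1/2}.\]
Let $j$ be large and $0<t\le1/j$. Since $\sum v_l<\infty$, only $O(1/t)$ indices have $l<j$ or $v_l\ge t$. As $\Psi$ is nondecreasing, the remaining $v_l$ have sum $\gg t^{1/2}$, which exceeds $t$. So the terms with $l\ge j$ and $v_l<1/j$ have sum at least $1/j$, and each is at most the sum of the smaller ones. By the greedy algorithm, their subsums fill an interval of length at least $1/j$. (This is Kakeya's classical observation.) By \eqref{eq.Nest} and compactness, the closure of $\mathcal O(r_j)_I$ contains a translate $J$ of this interval.

Now $\mathcal O(r_j)=\{\gamma\in\Gamma:\gamma_I\in\mathcal A\}$, where $\mathcal A$ is a finite intersection of translates of the window and of its complement. The boundary of $\mathcal A$ is nowhere dense, so its interior is dense in $J$. By Dirichlet's theorem there is a nonzero $\gamma\in\Gamma$ with $|\gamma_E|\ll j$ and $|\gamma_I|\le1/(2j)$. The interiors of $\mathcal A$ and $\mathcal A-\gamma_I$ meet, so there is $u$ with $u,u+\gamma\in\mathcal O(r_j)$. Then $X[u_E,r_j]+\gamma\subseteq X$. Since $r_j$ grows exponentially, this contradicts \eqref{eq.Rep} for large $j$.
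\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} J.~Aliste-Prieto and D.~Coronel, \emph{Tower systems for linearly repetitive Delone sets}, Ergodic Theory Dynam. Systems 31 (2011).

\bibitem{AK} D.~V.~Anosov and A.~B.~Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).

\bibitem{ABMST} P.~Arnoux, V.~Berth\'e, M.~Minervino, W.~Steiner and J.~M.~Thuswaldner, \emph{Nonstationary Markov partitions and multidimensional continued fraction algorithms}, arXiv:2508.16441.

\bibitem{BLM} M.~Baake, D.~Lenz and R.~V.~Moody, \emph{Characterization of model sets by dynamical systems}, Ergodic Theory Dynam. Systems 27 (2007).

\bibitem{BPV} D.~Badziahin, A.~Pollington and S.~Velani, \emph{On a problem in simultaneous Diophantine approximation: Schmidt's conjecture}, Ann. of Math. 174 (2011).

\bibitem{BST} V.~Berth\'e, W.~Steiner and J.~M.~Thuswaldner, \emph{Multidimensional continued fractions and symbolic codings of toral translations}, J. Eur. Math. Soc. 25 (2023).

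\bibitem{BBL} A.~Besbes, M.~Boshernitzan and D.~Lenz, \emph{Delone sets with finite local complexity: linear repetitivity versus positivity of weights}, Discrete Comput. Geom. 49 (2013).

\bibitem{BDM} X.~Bressaud, F.~Durand and A.~Maass, \emph{Necessary and sufficient conditions to be an eigenvalue for linearly recurrent dynamical Cantor systems}, J. London Math. Soc. 72 (2005).

\bibitem{Brj} A.~D.~Brjuno, \emph{Analytic form of differential equations}, Trans. Moscow Math. Soc. 25 (1971).

\bibitem{Cas} J.~W.~S.~Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem{CGM} M.~I.~Cortez, J.-M.~Gambaudo and A.~Maass, \emph{Rotation topological factors of minimal $\Z^d$-actions on the Cantor set}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{DL} D.~Damanik and D.~Lenz, \emph{Linear repetitivity, I. Uniform subadditive ergodic theorems and applications}, Discrete Comput. Geom. 26 (2001).

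\bibitem{Dur} F.~Durand, \emph{Linearly recurrent subshifts have a finite number of non-periodic subshift factors}, Ergodic Theory Dynam. Systems 20 (2000); corrigendum, 23 (2003).

\bibitem{EM} A.~Eskin and G.~Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in Random walks and geometry, de Gruyter, 2004.

\bibitem{GH} W.~H.~Gottschalk and G.~A.~Hedlund, \emph{Topological dynamics}, Amer. Math. Soc., 1955.

\bibitem{HaKW} E.~Harriss, H.~Koivusalo and J.~J.~Walton, \emph{When is a cut and project set substitutional?}, arXiv:2512.13659.

\bibitem{HKW} A.~Haynes, H.~Koivusalo and J.~Walton, \emph{Linear repetitivity and subadditive ergodic theorems for cut and project sets}, arXiv:1503.04091.

\bibitem{KW} H.~Koivusalo and J.~J.~Walton, \emph{Cut and project sets with polytopal window II: linear repetitivity}, Trans. Amer. Math. Soc. 375 (2022).

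\bibitem{LP} J.~C.~Lagarias and P.~A.~B.~Pleasants, \emph{Repetitive Delone sets and quasicrystals}, Ergodic Theory Dynam. Systems 23 (2003).

\bibitem{MH} M.~Morse and G.~A.~Hedlund, \emph{Symbolic dynamics II. Sturmian trajectories}, Amer. J. Math. 62 (1940).

\bibitem{Rau} G.~Rauzy, \emph{Nombres alg\'ebriques et substitutions}, Bull. Soc. Math. France 110 (1982).

\bibitem{Sch} M.~Schlottmann, \emph{Generalized model sets and dynamical systems}, in Directions in mathematical quasicrystals, CRM Monogr. Ser. 13, Amer. Math. Soc., 2000.

\bibitem{Wal} J.~J.~Walton, \emph{A characterisation of linear repetitivity for cut and project sets with general polytopal windows}, arXiv:2301.06997.

\end{thebibliography}

\end{document}
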